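\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\poly}{\mathop\mathrm{poly}}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ui}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Is Nearly Linear Time Possible for\\ Spectral Norm Kernel Low-Rank Approximation?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A rank-$k$ approximation to an $n\times n$ kernel matrix $K$ with nearly optimal Frobenius norm error can be found in time nearly linear in $n$. For the spectral norm, which governs the accuracy of eigenvalues and principal components, the standard tools (Nystr\"om sampling, random features and tensor sketching) can need quadratic time on high-dimensional data, even when $k=2$. We give a nearly linear time algorithm for a broad class of kernels. From the data matrix $A$ it computes, in $\tilde O((\nnz(A)k+nk^3)\poly(1/\epsilon))$ time, a rank-$k$ matrix whose error is within a factor $1+\epsilon$ of optimal \emph{in every unitarily invariant norm at once}, up to an inverse polynomial additive term. For Cauchy, inverse multiquadric and rational quadratic kernels, and for Euclidean distance matrices, the data and bandwidth are arbitrary. For Gaussian, Laplace, Mat\'ern and polynomial kernels the bound holds for data of bounded radius in any dimension. The leading term matches the $\nnz(A)k$ barrier that Musco and Woodruff established for the Frobenius norm alone. Behind the result is an operator that is within $\epsilon\,\sigma_{k+1}(K)$ of $K$ in the spectral norm and can be applied in near input sparsity time. It also gives algorithms for kernel ridge regression whose cost depends on the number of outlying eigenvalues instead of the statistical dimension.
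\end{abstract}

\section{Introduction}

Kernel methods see a dataset $a_1,\dots,a_n\in\R^d$ through the matrix $K\in\R^{n\times n}$ with entries $K_{i,j}=\psi(a_i,a_j)$, for some kernel function $\psi$. Common choices are the polynomial kernel $(1+a_i^Ta_j)^q$ and functions of the distance $r=\norm{a_i-a_j}$, such as the Gaussian kernel $e^{-r^2}$, the Laplace kernel $e^{-r}$ and the Cauchy kernel $1/(1+r^2)$. We absorb the bandwidth into the scale of the data. We let $A\in\R^{n\times d}$ have the points as its rows, and write $\nnz(A)$ for its number of nonzero entries.

The matrix $K$ is usually far larger than $A$, so one wants to compute with it without forming it. In low dimension, multipole methods do this to high accuracy \cite{GR87}. In high dimension, for many kernels, one high-accuracy product of $K$ with a vector already needs almost quadratic time under the strong exponential time hypothesis \cite{ACSS20}. The question is then which approximations of $K$ can be found in time close to the size of $A$.

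\subsection{Low-rank kernel approximation}

Let $\sigma_1(K)\ge\sigma_2(K)\ge\cdots$ be the singular values of $K$, with $\sigma_j(K)=0$ for $j>n$. Let $K_k$ be its singular value decomposition truncated to rank $k$. Most fast relative-error algorithms return a rank-$k$ matrix $B$ with
\begin{align}\label{eq:frob}
\norm{K-B}_F\le(1+\epsilon)\norm{K-K_k}_F .
\end{align}
On high-dimensional data this can say very little. Take the Gaussian kernel on sparse unit vectors, most pairs of which are nearly orthogonal. There is one eigenvalue of order $n$, whose eigenvector is nearly constant, and there is a bulk of $\Omega(n)$ eigenvalues of order $1$. The informative directions are the few whose eigenvalues stand above the bulk. Since $\norm{K-K_k}_F=\Omega(\sqrt n)$, a matrix satisfying \eqref{eq:frob} may miss all of them. The spectral norm guarantee
\begin{align}\label{eq:spec}
\norm{K-B}_2\le(1+\epsilon)\norm{K-K_k}_2=(1+\epsilon)\,\sigma_{k+1}(K)
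\end{align}
does not allow this.

The matrix $K_k$ is optimal in every unitarily invariant norm $\ui{\cdot}$, so the most one can ask is to compete with it in all of them. We normalize these norms by $\ui{e_1e_1^T}=1$ and ask for a single $B$ with
\begin{align}\label{eq:ui}
\ui{K-B}\le(1+\epsilon)\ui{K-K_k}+\delta\qquad\text{for every unitarily invariant norm.}
\end{align}
Here $\delta$ is a precision parameter, on which running times will depend only polylogarithmically.

\subsection{Fast algorithms for relative-error kernel approximation}

Guarantee \eqref{eq:frob} can be met for any positive semidefinite (PSD) matrix by reading $\tilde O(nk/\epsilon)$ entries, and similar results hold for Euclidean distance matrices \cite{MW17b,BCW20}. Musco and Woodruff \cite{MW17a}, whose paper is our starting point, asked how fast this can be done from $A$. They showed that for the Gaussian, polynomial and many other kernels, \eqref{eq:frob} is as hard as multiplying $A$ by an arbitrary matrix with $\Theta(k)$ columns. This makes $\nnz(A)k$ the natural target for the running time. Three lines of work give bounds in the spectral norm, and none of them gives \eqref{eq:spec} at this cost.

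\emph{Entry sampling.} The spectral bound of \cite{MW17b} has an extra additive term proportional to $\norm{K-K_k}_F/\sqrt k$. Algorithms that only read entries of $K$ need $\Omega(n^2)$ of them to achieve \eqref{eq:spec}, even for the Gaussian kernel on unit vectors and $k=2$ (Appendix \ref{app:limits}).

\emph{Low-dimensional embeddings.} Nystr\"om sampling \cite{MM17} and kernel sketches \cite{ANW14,AKK20,WZ20,WZ22} replace $K$ by the Gram matrix of explicit features. For spectral error $\lambda$, their bounds use at least $s_\lambda=\mathrm{tr}(K(K+\lambda I)^{-1})$ features per point. At $\lambda=\sigma_{k+1}(K)$ this \emph{statistical dimension} can be $\Omega(n)$, as it is in the example above. Random Fourier features \cite{RR07}, including their fastest implementations \cite{MSW26}, meet the same obstacle.

\emph{Density estimation.} Kernel density estimators give subquadratic algorithms for the top eigenvalue and for related sampling problems \cite{BIMW21,BIKSZ23,SSX25}. They are especially fast for kernels with polynomial tails \cite{BCIS18}. Their errors scale with $\sigma_1(K)$, which in the example is $\Omega(n)$ times the size of the bulk.

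\subsection{Our results}

We treat the kernels below. In the table, $r=\norm{a_i-a_j}$, the parameter $p$ is a fixed constant, and $\Delta\ge1$ is a known upper bound on the diameter of the dataset. The last column defines a quantity $\Gamma$ that enters the running time.

\begin{center}
\begin{tabular}{lll}
\hline
Kernel & $K_{i,j}$ & $\Gamma$\\
\hline
Rational quadratic (Cauchy, inverse multiquadric) & $(1+r^2)^{-p}$, \ $p>0$ & $1$\\
Euclidean distance and its powers & $r^p$, \ $0<p<2$ & $1$\\
Mat\'ern of order $p>0$ (Laplace) & $e^{-r}$ for $p=1/2$ & $e^{\Delta}$\\
Gaussian & $e^{-r^2}$ & $e^{\Delta^2}$\\
Polynomial & $(1+a_i^Ta_j)^q$ & $q\max_i K_{i,i}$\\
\hline
\end{tabular}
\end{center}

As in \cite{MW17a}, we count real arithmetic operations. We also allow elementary functions, exact random samples, and the SVD of an $n\times\ell$ matrix in $O(n\ell^2)$ time. Throughout, $k\ge1$ and $\epsilon,\delta\in(0,1)$. The notation $\tilde O$ hides factors polylogarithmic in $n$, $1/\epsilon$, $1/\delta$ and, for distance matrices, $\Delta$.

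\subsubsection{Low-rank approximation in every unitarily invariant norm}

\begin{theorem}[Nearly linear time kernel low-rank approximation]\label{thm:main}
For each kernel in the table there is an algorithm that, given $A$, runs in time
\[
\tilde O\big((\nnz(A)k+nk^3)\cdot\poly(\Gamma/\epsilon)\big)
\]
and outputs, in factored form, a matrix $B$ of rank at most $k$ that satisfies \eqref{eq:ui} with probability $99/100$.
\end{theorem}

There is no assumption on the dimension, on eigenvalue gaps or on the decay of the spectrum. In the first two rows of the table there is no assumption on the data at all. For unit vectors and constant degree, $\Gamma=O(1)$ in every row. To our knowledge, nearly linear time was not known for \eqref{eq:spec} for these kernels in high dimension (other than the polynomial kernel with $q=1$), even for constant $k\ge2$, $\epsilon$ and $\Gamma$.

The hard instances of \cite{MW17a} have bounded radius. Their reduction only rounds entries of the approximation, so it also applies to nonsymmetric $B$ and inverse polynomial $\delta$. Hence the term $\nnz(A)k$ cannot be improved for the Gaussian, polynomial or rational quadratic kernels without a corresponding improvement in multiplying a sparse matrix by a dense one. Theorem \ref{thm:main} shows that this cost suffices for all unitarily invariant norms.

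For the Gaussian kernel, the radius assumption is only needed when the optimal error is large.

\begin{theorem}[Gaussian kernel at any bandwidth]\label{thm:gauss}
Let $K$ be the Gaussian kernel matrix of an arbitrary dataset, and suppose $\sigma_{k+1}(K)\le1/2$. Then \eqref{eq:ui} can be achieved with probability $99/100$ in $\tilde O((\nnz(A)+n)\poly(k/\epsilon))$ time.
\end{theorem}

\subsubsection{Fast multiplication by kernel matrices}

Theorem \ref{thm:main} is derived from an approximation to all of $K$. This approximation need not have low rank, which is how it avoids the statistical dimension.

\begin{theorem}[Fast kernel operator]\label{thm:operator}
For each kernel in the table, within the time bound of Theorem \ref{thm:main}, one can construct a representation of a symmetric matrix $\tilde K$ such that with high probability
\[
\norm{K-\tilde K}_2\le\epsilon\,\sigma_{k+1}(K)+\delta .
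\]
Given any $x$, the product $\tilde Kx$ can be computed in $\tilde O\big((\nnz(A)+nk^2)\poly(\Gamma)/\epsilon^2\big)$ time.
\end{theorem}

Since $\tilde K$ is a fixed matrix, any iterative method can be run on it. We give two examples.

\begin{corollary}[Eigenvalues and kernel ridge regression]\label{cor:apps}
Each of the following can be done with probability $9/10$.
\begin{enumerate}
\item[(a)] Estimate each of $\sigma_1(K),\dots,\sigma_k(K)$ to additive error $\epsilon\sigma_{k+1}(K)+\delta$, within the time bound of Theorem \ref{thm:main}.
\item[(b)] Suppose $K$ is PSD, $\lambda\ge1/\poly(n)$, and $H=K+\lambda I$ satisfies $\sigma_{k+1}(H)\le\kappa\,\sigma_n(H)$ for a given $\kappa\ge1$. Given $y$, find $x$ with $\norm{x-H^{-1}y}_H\le\epsilon\norm{H^{-1}y}_H$ in time $\tilde O((\nnz(A)k+nk^3)\poly(\kappa\Gamma/\epsilon))$. Here $\norm{x}_H^2=x^THx$.
\end{enumerate}
\end{corollary}

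\subsubsection{Techniques and their sources}

We repeatedly remove a rank-$k$ part from the entrywise powers of the Gram matrix. What is left is a short sum of entrywise products $E\circ H$, where $E$ has small norm and can be applied quickly, and $H$ has bounded diagonal. We keep $E$ exactly and sketch only $H$. A sketch with $\tilde O(1/\epsilon^2)$ columns then suffices, whatever the ranks of the two factors. For distance kernels we first localize the data. We then add a dummy coordinate, which lets us charge the error to kernels of slightly larger bandwidth.

Several ingredients are borrowed. Truncating after each factor of a tensor product is the tensor-train SVD \cite{Ose11}, and recompression of entrywise products appears in \cite{KP17,GPWWW18}. Sketching a tensor product one factor at a time is from \cite{AKK20}. Randomly shifted grids are standard, as is the approximation of radial functions by sums of Gaussians \cite{BM10}. El Karoui \cite{ElK10} showed that for random high-dimensional data, $K$ is spectrally close to a linear kernel plus simple corrections. Our decomposition can be viewed as a worst-case counterpart of his theorem.

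\section{Fast multiplication for dot product kernels}\label{sec:dot}

We begin with kernels that are weighted power series in a Gram matrix. This covers the polynomial kernel directly, and all our other kernels will be reduced to it.

We write $\circ$ for the entrywise product and $G^{\circ q}$ for the entrywise power, with $G^{\circ0}=J$, the all ones matrix. The matrix $X\odot Y$ has as its $i$th row the tensor product of the $i$th rows of $X$ and $Y$, so $(X\odot Y)(X\odot Y)^T=XX^T\circ YY^T$. We assume that $A$ has no zero columns. We use Weyl's inequalities and interlacing freely, together with two facts about PSD matrices $E$ and $H$.
\begin{itemize}
\item[(F1)] The matrix $E\circ H$ is PSD, so $\circ$ preserves the order $\preceq$ in each argument. In particular, $\norm{E\circ H}_2\le\norm{E}_2\max_iH_{i,i}$.
\item[(F2)] If $D,D'$ are diagonal and $0\le D\le cD'$, then $\sigma_j(DED)\le c^2\sigma_j(D'ED')$ for all $j$. This holds because $D=CD'$ for a diagonal $C$ of norm at most $c$.
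\end{itemize}
``With high probability'' means with probability $1-\gamma$ for any prescribed $\gamma$, at the price of factors polylogarithmic in $1/\gamma$, which we also hide in $\tilde O$. Our algorithms use $\tilde O(n)$ such events, so a union bound with inverse polynomial $\gamma$ covers them all.

\subsection{Removing the large eigenvalues}

We use subspace iteration in the following standard form; see \cite{HMT11}.

\begin{lemma}[Subspace iteration]\label{lem:power}
Let $M\in\R^{n\times n}$, $\ell\le n$, $\theta=\sigma_{\ell+1}(M)$ and $\epsilon,\zeta\in(0,1)$. Let $M^{\mathrm{top}}$ consist of the terms in the SVD of $M$ with singular value above $(1+\epsilon)\theta$. Let $\Omega\in\R^{n\times\ell}$ be standard Gaussian, and let $\Pi$ be the orthogonal projection onto the range of $(MM^T)^tM\Omega$. For a suitable $t=O(\epsilon^{-1}\log(n/(\zeta\gamma)))$, with probability $1-\gamma$,
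\[
\norm{(I-\Pi)M^{\mathrm{top}}}_F\le\zeta\theta .
\]
\end{lemma}
\begin{proof}
Write $M=\sum_i\sigma_ix_iy_i^T$. The matrix $\Omega_1=[y_1,\dots,y_\ell]^T\Omega$ is square and standard Gaussian, so $\norm{\Omega}_2\norm{\Omega_1^{-1}}_2\le\poly(n/\gamma)$ with probability $1-\gamma$. If $\sigma_i>(1+\epsilon)\theta$, then $i\le\ell$ and the range contains
\[
\sigma_i^{-(2t+1)}(MM^T)^tM\Omega\Omega_1^{-1}e_i=x_i+\sum_{j>\ell}(\sigma_j/\sigma_i)^{2t+1}(y_j^T\Omega\Omega_1^{-1}e_i)\,x_j .
\]
Hence $\sigma_i\norm{(I-\Pi)x_i}\le\poly(n/\gamma)\,\theta(1+\epsilon)^{-2t}$. Square this and sum over $i$.
\end{proof}

When the requested $\ell$ exceeds $n$ we use $\ell=n$, for which $\theta=0$.

\begin{lemma}[Weighted deflation]\label{lem:deflate}
Let $H$ be PSD and let $W$ be diagonal. Using $\tilde O(k)$ products of $H$ with a vector and $\tilde O(nk^2)$ further time, one can find $Y\in\R^{n\times k}$ such that $YY^T\preceq H$ and, with high probability,
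\[
\norm{W(H-YY^T)W}_2\le2\,\sigma_{k+1}(WHW).
\]
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:power} to $M=H^{1/2}W$ with $\ell=k$ and $\epsilon=\zeta=1/5$. Then $\theta^2=\sigma_{k+1}(WHW)$, and $\Pi$ projects onto the range of $H^{1/2}X$, where $X=W(WHW)^t\Omega$. Let $Y$ be a factor of
\[
H^{1/2}\Pi H^{1/2}=HX(X^THX)^{+}X^TH .
\]
The right side shows that $Y$ can be computed at the stated cost. The left side shows that $YY^T\preceq H$. Finally, $\norm{W(H-YY^T)W}_2=\norm{(I-\Pi)M}_2^2\le(7\theta/5)^2\le2\theta^2$.
\end{proof}

\subsection{Sketching one factor of an entrywise product}

A random projection to a few dimensions gives a poor spectral approximation of a high-rank Gram matrix $YY^T$. It does, however, approximate the effect of $YY^T$ as an entrywise multiplier on any fixed PSD matrix.

\begin{lemma}\label{lem:jl}
Let $E\in\R^{n\times n}$ be PSD, let the $n$ rows of $Y$ have squared norm at most $\rho$, and let $\eta\in(0,1)$. Let $Z=YS$, where $S$ has $m=\tilde O(1/\eta^2)$ columns and independent $N(0,1/m)$ entries. With high probability,
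\[
\norm{E\circ(ZZ^T-YY^T)}_2\le\eta\rho\norm{E}_2 ,
\]
and the rows of $Z$ have squared norm at most $(1+\eta)\rho$.
\end{lemma}
\begin{proof}
The second claim is the first with $E=I$. For the first, scale so that $\rho=\norm{E}_2=1$. Let $g$ be a standard Gaussian vector and let $X=\diag(Yg)\,E\,\diag(Yg)$. Then $E\circ ZZ^T$ is the average of $m$ independent copies of $X$, and $\Ex X=E\circ YY^T\preceq I$ by (F1). Moreover,
\[
0\preceq X\preceq\norm{Yg}_\infty^2 I,\qquad \Pr\big[\norm{Yg}_\infty^2>x\big]\le2ne^{-x/2}.
\]
Let $\tau=C\log(nm/(\eta\gamma))$ for a large constant $C$. Let $X'=X$ if $\norm{Yg}_\infty^2\le\tau$, and $X'=0$ otherwise. With probability $1-\gamma/2$, this truncation changes none of the $m$ copies. It changes the mean by at most $2n(\tau+2)e^{-\tau/2}\le\eta/2$ in norm.

We have $0\preceq X'\preceq\tau I$ and $\Ex X'^2\preceq\tau I$. By the matrix Bernstein inequality \cite{Tro15}, the average of the truncated copies is within $\eta/2$ of its mean except with probability $2n\exp(-\Omega(m\eta^2/\tau))$. This is at most $\gamma/2$ for some $m=\tilde O(1/\eta^2)$.
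\end{proof}

\begin{lemma}[Sketching a multiplier]\label{lem:multiplier}
Let $E$ be PSD, and let $H=F_1F_1^T\circ\cdots\circ F_tF_t^T$, where all rows of each $F_s$ have norm at most $1$. One can find $Z$ with at most $m=\tilde O(t^2/\epsilon^2)$ columns such that with high probability
\[
\norm{E\circ(ZZ^T-H)}_2\le\epsilon\norm{E}_2 .
\]
This takes $m$ products of each $F_s$ with a Gaussian vector and $O(tnm^3)$ further time.
\end{lemma}
\begin{proof}
Put $\eta=\epsilon/(4t)$ and let $Z_0$ be the all ones column. Using independent sketches from Lemma \ref{lem:jl}, define
\[
F_s'=F_sS_s,\qquad Z_s=(Z_{s-1}\odot F_s')S_s',\qquad Z=Z_t .
\]
All squared row norms that occur are at most $(1+\eta)^{2t}\le2$. Let $H_{>s}$ be the entrywise product of the $F_jF_j^T$ with $j>s$. Consider the three matrices
\[
E\circ H_{>s}\circ Z_{s-1}Z_{s-1}^T\circ F_sF_s^T,\qquad
E\circ H_{>s}\circ Z_{s-1}Z_{s-1}^T\circ F_s'F_s'^T,\qquad
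E\circ H_{>s}\circ Z_sZ_s^T .
\]
The first two differ by at most $2\eta\norm{E}_2$ in norm. This is Lemma \ref{lem:jl} with $Y=F_s$ and the PSD matrix $E\circ H_{>s}\circ Z_{s-1}Z_{s-1}^T$, whose norm is at most $2\norm{E}_2$. The last two also differ by at most $2\eta\norm{E}_2$, by Lemma \ref{lem:jl} with $Y=Z_{s-1}\odot F_s'$ and the PSD matrix $E\circ H_{>s}$. In both cases the sketch is independent of these two inputs. Summing over $s$ gives total error $4t\eta\norm{E}_2=\epsilon\norm{E}_2$.
\end{proof}

If $Z$ has columns $z_1,\dots,z_m$, then $E\circ ZZ^T=\sum_j\diag(z_j)\,E\,\diag(z_j)$. This matrix can therefore be applied using $m$ products with $E$.

\subsection{Weighted power series}

\begin{theorem}[Fast operator for dot product kernels]\label{thm:core}
Let $U\in\R^{n\times d}$ have rows of norm at most $1$, and suppose that $U$ and $U^T$ can be applied to a vector in time $T_U\ge n+d$. Let $G=UU^T$ and
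\[
K=\sum_{q=0}^QV_q\,G^{\circ q}\,V_q ,
\]
where the $V_q$ are given nonnegative diagonal matrices. Let $W_q$ be the entrywise maximum of $V_q,\dots,V_Q$, and let
\[
\sigma^*=\max_{1\le q\le Q}\sigma_{k+1}(W_qG^{\circ q}W_q).
\]
In time $\tilde O((T_Uk+nk^3)\poly(Q/\epsilon))$ one can construct a symmetric $\tilde K$ such that $\norm{K-\tilde K}_2\le\epsilon\sigma^*$ with high probability. It can be applied in time $\tilde O((T_U+nk^2)\poly(Q)/\epsilon^2)$.
\end{theorem}
\begin{proof}
\emph{Deflation.} We construct matrices $L_q=Y_qY_q^T$ of rank at most $k$, starting with $L_0=J$. Obtain $L_1$ from Lemma \ref{lem:deflate} with $(H,W)=(G,W_1)$, and put $E_1=G-L_1$. For $2\le q\le Q$, obtain $L_q$ from Lemma \ref{lem:deflate} with $(H,W)=(L_{q-1}\circ L_1,W_q)$, and put $E_q=L_{q-1}\circ L_1-L_q$.

Each $E_q$ is PSD. By induction and (F1), $L_q\preceq L_{q-1}\circ L_1\preceq G^{\circ q}$. So the rows of $Y_q$ have norm at most $1$, and $\norm{W_qE_qW_q}_2\le2\sigma^*$. By (F2),
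\begin{align}\label{eq:small}
\norm{V_sE_qV_s}_2\le2\sigma^*\qquad\text{whenever } s\ge q .
\end{align}
The matrix $E_1$ can be applied in time $O(T_U+nk)$. Through the factor $Y_{q-1}\odot Y_1$, the matrices $L_{q-1}\circ L_1$ and $E_q$ with $q\ge2$ can be applied in time $O(nk^2)$. Thus the deflation takes $\tilde O(T_Uk+Qnk^3)$ time.

\emph{Decomposition.} For $q\ge2$ we have $G\circ L_{q-1}=L_q+E_q+E_1\circ L_{q-1}$. Starting from $G=L_1+E_1$ and multiplying repeatedly by $G$ gives, for $1\le s\le Q$,
\begin{align}\label{eq:telescope}
G^{\circ s}=L_s+\sum_{q=2}^sE_q\circ G^{\circ(s-q)}+\sum_{q=1}^sE_1\circ L_{q-1}\circ G^{\circ(s-q)} .
\end{align}
A diagonal scaling can be moved onto one factor of an entrywise product: $V(E\circ H)V=(VEV)\circ H$. So $K$ equals $\sum_{s=0}^QV_sL_sV_s$ plus $Q^2$ terms of the form $(V_sE_qV_s)\circ H$ with $s\ge q$. In each term, $H$ is an entrywise product of at most $Q$ matrices from the list $UU^T,Y_0Y_0^T,\dots,Y_QY_Q^T$.

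\emph{Sketching.} Keep $\sum_sV_sL_sV_s$ as it is. In each other term, replace $H$ by the sketch of Lemma \ref{lem:multiplier} with accuracy $\epsilon/(2Q^2)$. Call the result $\tilde K$. By \eqref{eq:small}, the total error is at most $\epsilon\sigma^*$. Each sketch has $\tilde O(Q^6/\epsilon^2)$ columns, which gives both time bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:operator} -- Polynomial Kernel]
Let $U$ have rows $a_i/\norm{a_i}$, with zero rows left as zero. Take $Q=q$ and $(V_s)_{i,i}^2=\binom qs\norm{a_i}^{2s}$. For $s'\ge s$ we have $\binom q{s'}\le\binom qs\binom q{s'-s}$, and so
\[
(V_{s'})_{i,i}^2\le(V_s)_{i,i}^2\,(V_{s'-s})_{i,i}^2\le(V_s)_{i,i}^2\,K_{i,i}.
\]
Since $V_sG^{\circ s}V_s\preceq K$, (F2) gives $\sigma^*\le\max_iK_{i,i}\cdot\sigma_{k+1}(K)$. Apply Theorem \ref{thm:core} with accuracy $\epsilon/\max_iK_{i,i}$.
\end{proof}

\section{Fast multiplication for distance kernels}\label{sec:dist}

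Write $K^{(\beta)}$ for the Gaussian kernel matrix with entries $e^{-\beta\norm{a_i-a_j}^2}$, and $K^{(\beta)}[S]$ for its principal submatrix on a set $S$ of points. We first approximate $K^{(\beta)}$ for an arbitrary dataset, with an error controlled by slightly wider Gaussians. The remaining kernels are mixtures of Gaussians. When the kernel has polynomial tails, those wider Gaussians are themselves present in the mixture with enough weight to pay for the error.

\subsection{A single Gaussian}

\begin{theorem}[Fast operator for one bandwidth]\label{thm:single}
There is $\Lambda=\tilde O(1)$, independent of $A$, $\beta$, $k$ and $\epsilon$, with the following property. For $\beta>0$ let
\[
\mu_k(\beta)=\max\Big\{\sigma_{k+1}\big(K^{(\beta')}[S]\big)\;:\;\beta/\Lambda\le\beta'\le\beta,\ \ \beta\diam(S)^2\le\Lambda\Big\}.
\]
In time $\tilde O((\nnz(A)k+nk^3)\poly(1/\epsilon))$ one can construct a symmetric $\tilde K$ such that, with high probability, $\norm{K^{(\beta)}-\tilde K}_2\le\epsilon\mu_k(\beta)+\delta$. It can be applied in time $\tilde O((\nnz(A)+nk^2)/\epsilon^2)$.
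\end{theorem}

Increasing $\Lambda$ only increases $\mu_k(\beta)$, so the statement also holds for any larger $\Lambda$.

\begin{proof}
\emph{Step 1: localization.} Define $\rho$ by $\beta\rho^2=\ln(2n/\delta)$. Apply a Gaussian Johnson--Lindenstrauss map to $m_0=O(\log(n/\gamma))$ dimensions, preserving all distances between data points within a factor $2$. The projected points are used only to form partitions.

Draw $T=\lceil\log_2(n/\gamma)\rceil$ independent, uniformly shifted grids of side $8m_0\rho$. Call a point \emph{padded} in a grid if its projection is more than $2\rho$ from the boundary of its cell. This has probability $(1-\frac1{2m_0})^{m_0}\ge\frac12$, so with high probability every point is padded in some grid. A padded point shares its cell with every data point within original distance $\rho$.

Let $P_t$ be the diagonal $0/1$ matrix selecting the points that are first padded in grid $t$. Let $C_t$ be the block diagonal part of $K^{(\beta)}$ with respect to the cells of that grid. Every entry of $K^{(\beta)}-\sum_tP_tC_t$ lies in $[0,e^{-\beta\rho^2}]$, so this matrix has norm at most $\delta/2$.

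It therefore suffices to approximate each block $K^{(\beta)}[S]$ with error $(\epsilon\mu_k(\beta)+\delta/2)/T$. We then substitute the approximations into $\sum_tP_tC_t$ and average the result with its transpose. The cells of one grid partition the rows of $A$, so costs that are linear in $\nnz(A_S)$ and $|S|$ add up to the stated bounds. Here $A_S$ consists of the rows of $A$ in $S$.

\emph{Step 2: a power series on each cell.} Each cell $S$ has $\diam(S)\le16m_0^{3/2}\rho$. Set
\[
b=\lceil512\,m_0^3\ln(2n/\delta)\rceil,\qquad\Lambda=b^2,
\]
so that $2\beta\diam(S)^2\le b$. Fix $c\in S$. For $i\in S$, append one coordinate and define
\[
x_i=\big(\sqrt{2\beta}\,(a_i-a_c),\ b\big),\qquad g_i=\norm{x_i}^2\in[b^2,\,b^2+b].
\]
The new coordinate leaves distances unchanged and makes the norms nearly equal. Let $U$ have rows $x_i/\sqrt{g_i}$, and let $G=UU^T$. After deleting the zero columns of $A_S$, we can apply $U$ and $U^T$ in time $O(\nnz(A_S)+|S|)$.

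Let $\pi_q(g)=e^{-g}g^q/q!$. Expanding $e^{t\,x_i^Tx_j}$ gives, for every $t>0$,
\begin{align}\label{eq:poisson}
K^{(t\beta)}_{i,j}=e^{-t\norm{x_i-x_j}^2/2}=\sum_{q\ge0}\sqrt{\pi_q(tg_i)}\;G_{i,j}^q\;\sqrt{\pi_q(tg_j)} .
\end{align}
Each term of this series is a PSD matrix. Take $t=1$ and $V_q=\diag(\sqrt{\pi_q(g_i)})$, and truncate at $Q=4b^2+\lceil\ln(2nT/\delta)\rceil$. A Poisson variable with mean $g_i\le2b^2$ exceeds $Q$ with probability at most $e^{(e-1)g_i-Q}\le\delta/(2nT)$. So the discarded part has trace, and hence norm, at most $\delta/(2T)$.

\emph{Step 3: comparison with wider Gaussians.} For $1\le q\le Q$, let $W_q$ be as in Theorem \ref{thm:core} and let $t_q=\min(1,q/b^2)\in[1/\Lambda,1]$. We claim that
\begin{align}\label{eq:weights}
(W_q)_{i,i}^2\le11\,b\,\pi_q(t_qg_i).
\end{align}
If $q\ge g_i$, then $t_q=1$ and $\pi_s(g_i)$ decreases for $s\ge q$, so $(W_q)_{i,i}^2=\pi_q(g_i)$. If $q<g_i$, then $q\le2b^2$ and $t_qg_i=q(1+y)$ for some $0\le y\le1/b$. Using $\ln(1+y)\ge y-y^2/2$ and $q!\le e\sqrt q\,(q/e)^q$,
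\[
\pi_q(t_qg_i)=\pi_q(q)\,e^{q(\ln(1+y)-y)}\ge\frac{e^{-qy^2/2}}{e\sqrt q}\ge\frac1{e^2\sqrt2\,b}\ge\frac1{11b}.
\]
Since $(W_q)_{i,i}\le1$, this proves \eqref{eq:weights}.

By \eqref{eq:poisson}, \eqref{eq:weights} and (F2),
\[
\sigma_{k+1}(W_qG^{\circ q}W_q)\le11b\,\sigma_{k+1}\big(K^{(t_q\beta)}[S]\big)\le11b\,\mu_k(\beta).
\]
Apply Theorem \ref{thm:core} with accuracy $\epsilon/(11bT)$. As $b$, $Q$ and $T$ are all $\tilde O(1)$, the theorem follows.
\end{proof}

To use Theorem \ref{thm:single} we must compare eigenvalues at different bandwidths.

\begin{lemma}\label{lem:compare}
Let $0<\beta'\le\beta$, and suppose that all points of $S$ lie within distance $\rho$ of $a_c$ for some $c\in S$. Then for all $j$,
\[
\sigma_j\big(K^{(\beta')}[S]\big)\le e^{2(\beta-\beta')\rho^2}\,\sigma_j\big(K^{(\beta)}\big).
\]
\end{lemma}
\begin{proof}
Let $H=K^{(\beta-\beta')}[S]$ and let $h$ be its column $c$. Since $H$ is PSD and $H_{c,c}=1$, taking a Schur complement gives $H\succeq hh^T$. By (F1),
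\[
K^{(\beta)}[S]=K^{(\beta')}[S]\circ H\succeq\diag(h)\,K^{(\beta')}[S]\,\diag(h).
\]
All entries of $h$ are at least $e^{-(\beta-\beta')\rho^2}$. Now use (F2) and interlacing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:operator} -- Gaussian Kernel]
Here $K=K^{(1)}$, and Lemma \ref{lem:compare} gives $\mu_k(1)\le\Gamma^2\sigma_{k+1}(K)$. Apply Theorem \ref{thm:single} with accuracy $\epsilon/\Gamma^2$.
\end{proof}

\subsection{Mixtures of Gaussians}

The remaining kernels have the following classical representations, each with its own constant $c_p>0$:
\begin{align*}
\text{rational quadratic:}&\quad\int_0^\infty e^{-\beta r^2}w(\beta)\frac{d\beta}\beta, & w(\beta)&=c_p\,\beta^{p}e^{-\beta},\\
\text{Mat\'ern:}&\quad\int_0^\infty e^{-\beta r^2}w(\beta)\frac{d\beta}\beta, & w(\beta)&=c_p\,\beta^{-p}e^{-1/(4\beta)},\\
\text{distance:}&\quad\int_0^\infty(1-e^{-\beta r^2})w(\beta)\frac{d\beta}\beta, & w(\beta)&=c_p\,\beta^{-p/2}.
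\end{align*}
Set $\beta_*=1/\Delta$ for the Mat\'ern kernel and $\beta_*=0$ for the other two. In all three cases $\Gamma=e^{\beta_*\Delta^2}$, and
\begin{align}\label{eq:regular}
w(\beta)\le\Gamma\,(\beta/\beta')^p\,w(\beta')\qquad\text{for }\beta\ge\beta'\ge\beta_*,\ \beta'>0 .
\end{align}
For the Mat\'ern kernel this holds because $w(\beta)/w(\beta')\le e^{1/(4\beta')}\le e^{\Delta/4}$.

We discretize by the trapezoidal rule in $\ln\beta$. For $0<h\le1$ and $u\ge1$, let
\[
\beta_j=e^{jh},\qquad\nu_j=h\,w(\beta_j),\qquad M_{h,u}=\sum_{|jh|\le u}\nu_jK^{(\beta_j)},\qquad\nu_{h,u}=\sum_{|jh|\le u}\nu_j .
\]
Let $\hat K_{h,u}=\nu_{h,u}J-M_{h,u}$ and $\Delta_0=\Delta$ for distance matrices. Otherwise let $\hat K_{h,u}=M_{h,u}$ and $\Delta_0=1$. The next lemma is proved in Appendix \ref{app:proofs}.

\begin{lemma}[Quadrature]\label{lem:quad}
There are constants $c,C>0$, depending only on $p$, such that $\nu_{h,u}\le Ce^u$ and $\norm{K-\hat K_{h,u}}_2\le Cn\Delta_0^2\,(e^{-c/h}+e^{-cu})$.
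\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:operator} -- Rational Quadratic, Mat\'ern and Distance Kernels]
Choose $u\ge1$ of size $O(\log(2n\Delta_0/\delta))$ with $2Cn\Delta_0^2e^{-cu}\le\delta/3$, and put $\delta'=\delta/(3Ce^u)$. Let $\Lambda\ge u$ be large enough for Theorem \ref{thm:single} with additive error $\delta'$. Set $h=1/\Lambda$ and $u'=u+\ln\Lambda$. Both $\hat K_{h,u}$ and $\hat K_{h,u'}$ are within $\delta/3$ of $K$. The algorithm uses the first, and the analysis uses the second. Since $J$ has rank one,
\begin{align}\label{eq:mixtail}
\sigma_{k+2}(M_{h,u'})\le\sigma_{k+1}(K)+\delta/3 .
\end{align}

Fix $j$ with $|jh|\le u$, and fix $\beta'$ and $S$ as in the definition of $\mu_{k+1}(\beta_j)$. Let $i$ be the smallest integer with $\beta_i\ge\max(\beta',\min(\beta_*,\beta_j))$. We make three observations.
\begin{itemize}
\item We have $\beta_j/\Lambda\le\beta_i\le\beta_j$. So $|ih|\le u'$, and $\nu_iK^{(\beta_i)}\preceq M_{h,u'}$.
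\item Either $i=j$ or $\beta_i\ge\beta_*$. So $\nu_j\le\Gamma\Lambda^p\nu_i$ by \eqref{eq:regular}.
\item We have $\beta_{i-1}<\beta'+\beta_*$ and $\beta_i-\beta_{i-1}\le h\beta_j$. So $(\beta_i-\beta')\diam(S)^2\le h\Lambda+\beta_*\Delta^2=1+\ln\Gamma$.
\end{itemize}
Combining these with Lemma \ref{lem:compare} and maximizing over $\beta'$ and $S$ gives
\begin{align}\label{eq:charge}
\nu_j\,\mu_{k+1}(\beta_j)\le e^2\,\Gamma^3\Lambda^p\,\sigma_{k+2}(M_{h,u'}).
\end{align}

There are at most $3u\Lambda=\tilde O(1)$ such indices $j$. For each, apply Theorem \ref{thm:single} to $K^{(\beta_j)}$ with rank parameter $k+1$, accuracy $\epsilon/(3e^2u\Gamma^3\Lambda^{p+1})$ and additive error $\delta'$. Substitute the results into $\hat K_{h,u}$ to obtain $\tilde K$. By \eqref{eq:charge} and \eqref{eq:mixtail},
\[
\norm{K-\tilde K}_2\le\delta/3+\epsilon\,\sigma_{k+2}(M_{h,u'})+\nu_{h,u}\delta'\le\epsilon\,\sigma_{k+1}(K)+\delta .\qedhere
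\]
\end{proof}

\section{From fast multiplication to low-rank approximation}

For the spectral norm it is enough to run a standard iterative method on $\tilde K$. To handle all unitarily invariant norms, we oversample by a factor $O(1/\epsilon)$ and bound each singular value of the residual. The following lemma is proved in Appendix \ref{app:proofs}.

\begin{lemma}\label{lem:residual}
In the setting of Lemma \ref{lem:power}, take $\zeta=\epsilon/5$ and $k\le\ell$, and let $B=(\Pi M)_k$. With high probability, for all $j\ge1$,
\[
\sigma_j(M-B)\le(1+\epsilon)\max\big(\sigma_{k+j}(M),\ (1+\epsilon)\sigma_{\ell+1}(M)\big).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $k\le n$. Write $\sigma_j=\sigma_j(K)$. Let $m_1=2k+\lceil k/\epsilon\rceil$, $\ell=k+m_1$ and $\delta'=\delta/(5n)$. Theorem \ref{thm:operator}, with rank parameter $\ell$, gives a matrix $M$ with $\eta:=\norm{K-M}_2\le\epsilon\sigma_{\ell+1}+\delta'$. Output the matrix $B$ of Lemma \ref{lem:residual}. Computing it takes $\tilde O(\ell/\epsilon)$ products with $M$ and $O(n\ell^2)$ further time, which is within the stated bound.

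For $j\le m_1$ we have $k+j\le\ell$, so by Weyl's inequality
\begin{align}\label{eq:head}
\sigma_j(K-B)\le(1+\epsilon)^2(\sigma_{k+j}+\eta)+\eta\le(1+8\epsilon)\sigma_{k+j}+5\delta' .
\end{align}
For $j>m_1$ we use only that $B$ has rank at most $k$, which gives $\sigma_j(K-B)\le\sigma_{j-k}$. For any $m>m_1$, the excess telescopes:
\begin{align}\label{eq:tail}
\sum_{j=m_1+1}^m(\sigma_{j-k}-\sigma_{j+k})\le2k\,\sigma_{m_1+1-k}\le2\epsilon\sum_{j=1}^{m_1}\sigma_{k+j}.
\end{align}
The last step holds because $\sigma_{m_1+1-k}\le\sigma_{k+j}$ for all $j\le\lceil k/\epsilon\rceil$. By \eqref{eq:head} and \eqref{eq:tail}, for every $m\le n$,
\[
\sum_{j\le m}\sigma_j(K-B)\le(1+10\epsilon)\sum_{j\le m}\sigma_j(K-K_k)+\delta .
\]
So the singular values of $K-B$ are weakly majorized by the vector $(1+10\epsilon)\,\sigma(K-K_k)+\delta e_1$. The Ky Fan dominance theorem \cite{Bha97} and the triangle inequality give $\ui{K-B}\le(1+10\epsilon)\ui{K-K_k}+\delta$ for every unitarily invariant norm. Rescale $\epsilon$.
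\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
Take a maximal set of data points whose pairwise kernel values are less than $1/(2k)$. If it had $k+1$ points, their kernel matrix would have all eigenvalues above $1/2$ by Gershgorin's theorem, contradicting $\sigma_{k+1}(K)\le1/2$. So by maximality the data can be split into at most $k$ parts $S_c\ni c$, with $K_{i,c}\ge1/(2k)$ for all $i\in S_c$.

By Lemma \ref{lem:compare}, $\sigma_{k+1}(K^{(\beta')}[S_c])\le4k^2\sigma_{k+1}(K)$ for all $\beta'\le1$. A PSD matrix with at most $k$ diagonal blocks is at most $k$ times its block diagonal part in the order $\preceq$. Hence $\sigma_{k^2+1}(K^{(\beta')})\le4k^3\sigma_{k+1}(K)$, and so $\mu_{k^2}(1)\le4k^3\sigma_{k+1}(K)$.

Theorem \ref{thm:single}, with rank parameter $k^2$ and accuracy $\epsilon/(4k^3)$, now gives an operator with error $\epsilon\sigma_{k+1}(K)+\delta$. It is built and applied in time $\tilde O((\nnz(A)+n)\poly(k/\epsilon))$. The hypothesis persists when $k$ is increased to $\ell$, so the proof of Theorem \ref{thm:main} applies.
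\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:apps}]
(a) By \cite[Theorem 1]{MM15}, $O(k\log(n)/\epsilon)$ products with a symmetric matrix $M$ suffice to find, with probability $99/100$, unit vectors $z_1,\dots,z_k$ with $\big|\norm{Mz_i}^2-\sigma_i(M)^2\big|\le\epsilon\sigma_{k+1}(M)^2$. Take $M=\tilde K$, output the numbers $\norm{\tilde Kz_i}$, apply Weyl's inequality, and rescale $\epsilon$ and $\delta$.

(b) Assume $\epsilon\le1/4$. Use Theorem \ref{thm:operator} with accuracy $\epsilon/\kappa$ and $\delta=\min(\epsilon\lambda,1/2)$. Then $\norm{K-\tilde K}_2\le2\epsilon\sigma_n(H)$, so $\tilde H=\tilde K+\lambda I$ satisfies $(1-2\epsilon)H\preceq\tilde H\preceq(1+2\epsilon)H$. It follows that $\norm{\tilde H^{-1}y-H^{-1}y}_H\le4\epsilon\norm{H^{-1}y}_H$. Apart from its $k$ largest eigenvalues, $\tilde H$ has condition number at most $3\kappa$. The conjugate gradient method therefore solves $\tilde Hx=y$ to relative error $\epsilon$ in the $\tilde H$ norm within $k+O(\sqrt\kappa\log(1/\epsilon))$ iterations \cite{AL86}. Rescale $\epsilon$.
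\end{proof}

\section{Conclusion}

For many standard kernels, a rank-$k$ approximation that is nearly optimal in the spectral norm, and in all other unitarily invariant norms, can be computed in about the time needed to multiply $A$ by $k$ vectors, plus $n\poly(k)$. The cost is governed by the number of large eigenvalues. A long flat tail, which makes explicit feature maps expensive, adds nothing to it.

Our results leave two main questions open. First, we do not remove the factor $k$ from $\nnz(A)k$. By \cite{MW17a} this would require input sparsity time multiplication of a sparse matrix by a dense one. It would be interesting to see how far the recent algorithms for selected entries of thin matrix products \cite{AV26} can go in this direction. Second, for kernels with exponential tails our bound is almost linear only when $\Gamma=n^{o(1)}$, or in the setting of Theorem \ref{thm:gauss}. We do not know whether \eqref{eq:spec} can be achieved in almost linear time for every Gaussian kernel matrix. Appendix \ref{app:limits} gives evidence that for polynomial kernels some restriction is needed.

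\clearpage
\appendix

\section{Limits of spectral norm approximation}\label{app:limits}

We give two simple obstructions. Both use the familiar device of hiding one pair in a nearly diagonal matrix; compare \cite{MW17b}.

\begin{lemma}\label{lem:pair}
Let $0<\alpha\le1$ and $i\ne j$, and suppose $\norm{X-I-\alpha(e_ie_j^T+e_je_i^T)}_2\le\alpha/4$. If $B$ has rank at most $3$ and $\norm{X-B}_2\le1+\alpha/2$, then $i$ or $j$ is among the $O(1/\alpha^2)$ columns of $B$ of largest norm.
\end{lemma}
\begin{proof}
For $v=(e_i+e_j)/\sqrt2$ we have $v^TXv\ge1+3\alpha/4$, so $v^TBv\ge\alpha/4$. Hence column $i$ or column $j$ of $B$ has norm at least $\alpha/6$. On the other hand $\norm{B}_2\le4$, so $\norm{B}_F^2\le48$.
\end{proof}

\paragraph{Access to the points is necessary.} Take the points $e_1,\dots,e_n$, and replace $e_j$ by $e_i$ for a random pair $i\ne j$. With $\tau=e^{-2}$, the Gaussian kernel matrix is $K=\tau J+(1-\tau)X$, where $X=I+e_ie_j^T+e_je_i^T$. Thus $\sigma_3(K)\le1-\tau$. Suppose $B$ satisfies \eqref{eq:spec} with $k=2$ and $\epsilon=1/2$. Then Lemma \ref{lem:pair} applies to $(B-\tau J)/(1-\tau)$ with $\alpha=1$, so reading $O(1)$ further columns of $K$ reveals the pair. Finding a random pair takes $\Omega(n^2)$ entry queries, and therefore so does finding $B$.

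\paragraph{Homogeneous polynomial kernels.} In the light bulb problem one is given $n$ random vectors in $\{\pm1\}^d$ and must find a planted pair with correlation at least a constant $\rho>0$. The algorithm of \cite{KKK18} takes $n^{2\omega/3+o(1)}$ time in low dimension, where $\omega\ge2$ is the matrix multiplication exponent.

Fix $\eta>0$, let $d=\lceil n^\eta\rceil$ and $q=\lceil3/\eta\rceil$, and scale the vectors to unit norm. For the kernel $(a_i^Ta_j)^q$, the planted entry is some $\alpha\ge\rho^q$. With probability $1-o(1)$, all other off-diagonal entries have magnitude $O(\log(n)/d)^{q/2}=o(1/n)$, so $\sigma_2(K)=1+o(1)$. By Lemma \ref{lem:pair}, a matrix satisfying \eqref{eq:spec} with $k=1$ and $\epsilon=\rho^q/4$ reveals the pair in $O(nd)$ further time. Extending Theorem \ref{thm:main} to homogeneous polynomial kernels of constant degree would thus solve these light bulb instances in time $n^{1+\eta+o(1)}$ for every $\eta>0$.

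\section{Additional proofs}\label{app:proofs}

\begin{proof}[Proof of Lemma \ref{lem:quad}]
In all three cases $w(e^x)\le Ce^{|x|}$, which gives the bound on $\nu_{h,u}$ after enlarging $C$. Fix an entry of $K$ and substitute $\beta=e^z$. The entry equals $\int_\R F(z)\,dz$, where $F(z)$ is $w(e^z)e^{-r^2e^z}$ or $w(e^z)(1-e^{-r^2e^z})$, and powers $\beta^a$ are read as $e^{az}$. The corresponding entry of $\hat K_{h,u}$ is $h\sum_{|jh|\le u}F(jh)$.

The function $F$ is entire. For $z=x+iy$ with $|y|\le\pi/3$ we have $\mathrm{Re}\,e^{\pm z}\ge e^{\pm x}/2$. So in the three cases $|F(z)|/c_p$ is at most
\[
e^{px}e^{-e^x/2},\qquad e^{-px}e^{-e^{-x}/8},\qquad e^{-px/2}\min(2,\Delta^2e^x).
\]
Each of these is at most $C\Delta_0^2e^{-c|x|}$.

We use \cite[Theorem 5.1]{TW14}. It states that if $F$ is analytic in the strip $|y|<a$, tends to zero uniformly there as $|x|\to\infty$, and satisfies $\int|F(x+iy)|\,dx\le N$ for all $|y|<a$, then
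\[
\Big|h\sum_{j\in\mathbb Z}F(jh)-\int_\R F\Big|\le\frac{2N}{e^{2\pi a/h}-1}.
\]
With $a=\pi/3$ this error is $O(\Delta_0^2e^{-c/h})$. The terms with $|jh|>u$ contribute $O(\Delta_0^2e^{-cu})$. Finally, the spectral norm of a matrix is at most $n$ times its largest entry in absolute value.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:residual}]
Let $M'=M-M^{\mathrm{top}}$, so that $\norm{M'}_2\le(1+\epsilon)\theta\le2\theta$. Let $P$ be the projection onto the row space of $M^{\mathrm{top}}$; then $M'P=0$. Define
\[
R=M^T(I-\Pi)M,\qquad R_0=M'^T(I-\Pi)M',\qquad N=M^TM-R,\qquad N_0=M^TM-R_0 .
\]
By Lemma \ref{lem:power},
\[
\norm{N-N_0}_F=\norm{R-R_0}_F\le2\cdot\zeta\theta\cdot2\theta+\zeta^2\theta^2\le5\zeta\theta^2 .
\]
We have $N=(\Pi M)^T(\Pi M)$, and the columns of $B$ lie in the range of $\Pi$. Hence
\[
(M-B)^T(M-B)=R+N-N_k ,
\]
where $N_k=B^TB$ is a rank-$k$ truncation of $N$.

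Fix $j$. Let $\tau=\max(\sigma_{k+j}(M),(1+\epsilon)\theta)^2$ and $f(x)=\min(x,\tau)$. Since $N\preceq M^TM$, at most $k+j-1$ eigenvalues of $N$ exceed $\tau$. So $N-N_k\preceq f(N)+X$ for some PSD matrix $X$ of rank at most $j-1$, and therefore
\[
\sigma_j(M-B)^2\le\norm{f(N)+R}_2 .
\]
Now $N_0=(M^{\mathrm{top}})^TM^{\mathrm{top}}+M'^T\Pi M'$, and these two summands act on the ranges of $P$ and $I-P$ respectively. Thus
\[
f(N_0)+R_0\preceq\tau P+M'^T\Pi M'+R_0=\tau P+M'^TM'\preceq\tau I .
\]
Since $f$ is $1$-Lipschitz, $\norm{f(N)-f(N_0)}_F\le\norm{N-N_0}_F$. To see this, write both differences in an eigenbasis of $N$ on the left and an eigenbasis of $N_0$ on the right, and compare entries. Altogether,
\[
\sigma_j(M-B)^2\le\tau+10\zeta\theta^2\le(1+2\epsilon)\tau\le(1+\epsilon)^2\tau .\qedhere
\]
\end{proof}

\end{document}
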